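\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\N}{\mathbf N}
\newcommand{\F}{\mathbf F}\newcommand{\C}{\mathbf C}\newcommand{\A}{\mathbf A}
\newcommand{\LL}{\mathbf L}\newcommand{\so}{\mathscr O}\newcommand{\rg}{\mathrm R\Gamma}
\newcommand{\eet}{\text{\rm\'et}}\newcommand{\crr}{\mathrm{cr}}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Syn}{Syn}\DeclareMathOperator{\HK}{HK}\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Jac}{Jac}\DeclareMathOperator{\Fitt}{Fitt}\DeclareMathOperator{\Tr}{Tr}
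\DeclareMathOperator{\HT}{ht}\DeclareMathOperator{\TC}{TC}

\begin{document}
\title{Syntomic complexes and $p$-adic nearby cycles of singular models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Colmez and Nizio{\l} compared syntomic sheaves and $p$-adic nearby cycles, up to bounded torsion, for semistable schemes. We treat all flat schemes with smooth generic fiber, with no hypothesis on the reduction. In weight $r$, the Fontaine-Messing map is bijective in degrees $<r$ and injective in degree $r$, up to $p^N$. For a local complete intersection whose Jacobian ideal contains $p^h$, one can take $N=rh+C$, where $C$ is uniform among schemes defined by equations of bounded size. The coefficient $r$ is optimal, and $C$ must depend on the degrees of the equations. As an application, we describe the torsion \'etale cohomology of smooth affinoids by differential forms, with constants linear in the defect of smoothness.
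\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Throughout, $K$ is a complete discretely valued field of characteristic $0$ whose residue field $k$ is perfect of characteristic $p$. We write $\so_K$ for its ring of integers, $\varpi$ for a uniformizer, $e$ for the absolute ramification index, and $\C$ for a completed algebraic closure. If $X$ is of finite type over $\so_K$, then $X_0$ is its special fiber, $X_n=X\otimes\Z/p^n$, $X_\eta$ is the rigid generic fiber of its $p$-adic completion, and $X_\C$ is the base change of $X_\eta$ to $\C$.

\subsection{Statement of the main results}
\subsubsection{The Fontaine-Messing map for singular models}
Let $X$ be flat and of finite type over $\so_K$, with the trivial log-structure, and let $r\geq0$. Denote by $\mathscr S_n(r)_X$ the syntomic complex modulo $p^n$ on $X_{0,\eet}$. It is the fiber of $p^r-\varphi$ on filtered crystalline cohomology, taken in the derived sense if $X$ is not a local complete intersection. For $\iota:X_0\to X$ and $j:X_K\to X$, the construction of Fontaine-Messing \cite{FM} gives maps
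\begin{equation}\label{FMmap}
\alpha^{\rm FM}_{r,n}:\quad\mathscr H^i(\mathscr S_n(r)_X)\to\iota^*R^ij_*\Z/p^n(r)',
\end{equation}
where $\Z_p(r)'$ is the usual rescaling of $\Z_p(r)$.

Suppose that $X_K$ is smooth of pure dimension $d$. The \emph{Jacobian ideal} $\Jac(X)=\Fitt_d\Omega^1_{X/\so_K}$ then contains a power of $p$. We say that $X$ has \emph{complexity $\leq(m,D)$} if it is covered by affine opens that can be defined in $\A^m_{\so_K}$ by equations of degree $\leq D$. Every $X$ has this property for some $m$ and $D$.

\begin{theorem}\label{main}
Let $X$ be a flat $\so_K$-scheme of finite type and of complexity $\leq(m,D)$, with smooth equidimensional generic fiber, and let $p^h\in\Jac(X)$. For all $n$, the kernel of \eqref{FMmap} for $0\leq i\leq r$ and its cokernel for $0\leq i\leq r-1$ are killed by $p^N$, where:

{\rm(i)} $N=rh+C$, if $X$ is a local complete intersection;

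{\rm(ii)} $N=ah+C$ in general, for an integer $a=a(r,m)$.

\noindent The constant $C$ depends only on $p,e,r,m$ and $D$.
\end{theorem}

For semistable schemes and their base changes, with their log-structures, Colmez and Nizio{\l} \cite[Th.~1.1]{CN} proved that the period map is bijective up to bounded torsion for $i\leq r$. This extended work of Kato \cite{Ka}, Kurihara \cite{Ku} and Tsuji \cite{Ts}. For the prismatic syntomic complexes of \cite{BMS2}, Bhatt and Mathew \cite{BM} proved an exact comparison on regular schemes, in the range of degrees of Theorem~\ref{main}. These results all require the model to be regular or log-smooth. Theorem~\ref{main} allows models that are not normal or Cohen-Macaulay, and arbitrary special fibers. Its proof uses the semistable case.

The range of degrees cannot be improved: without a log-structure, the cokernel in degree $r$ is unbounded already for smooth schemes \cite{Ku,BM}. Remark~\ref{degreer} describes this cokernel in general. We do not treat divisors at infinity.

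\subsubsection{\'Etale cohomology of smooth affinoids}
In \cite[Rem.~1.7]{CN} it is suggested that the description of \'etale cohomology by differential forms should hold for all smooth affinoids, with constants controlled by valuations of Jacobians. The description with $\Q_p$-coefficients was obtained in \cite{CN2}, by descent from semistable models. We prove the quantitative statement. Let $\DR(X,r)$ be the derived de Rham complex modulo the $r$-th step of its Hodge filtration. The period map gives a Bloch-Kato exponential on it.

\begin{corollary}\label{forms}
In Theorem~\ref{main}, let $X\subset\A^m_{\so_K}$ be defined by equations of degree $\leq D$. For $1\leq i\leq r-1$, the maps
$$H^{i-1}(X_n,\Omega^\bullet_{X_n/\so_K})\longleftarrow H^{i-1}(\DR(X,r)_n)\xrightarrow{\ \exp\ }H^i_{\eet}(X_\eta,\Z/p^n(r)')$$
have kernel and cokernel killed by $p^N$, with $N$ as in that theorem.
\end{corollary}

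By Elkik's algebraization theorem \cite[Th.~7]{El}, this covers every flat affine formal model of a smooth equidimensional affinoid.

\subsubsection{Optimality}
\begin{theorem}\label{sharp}
{\rm(i)} Fix $r\geq2$ and $b\geq2$ prime to $p$. There are complete intersections over $W(\overline\F_p)$, of complexity $\leq(1,b)$ and with $h$ arbitrarily large, for which the conclusion of Theorem~\ref{main} requires $N\geq(r-\frac1b)h-O(1)$.

{\rm(ii)} Fix $r\geq2$. Over a suitable fixed $K$, there are complete intersections of complexity $\leq(2,D)$, with $h=3$ and $D$ arbitrarily large, for which it requires $N\geq\log_pD-O(1)$. The same lower bound holds in Corollary~\ref{forms} for regular $X$ with $h=1$.

{\rm(iii)} Let $X$ be a flat local complete intersection. If the conclusion of Theorem~\ref{main} holds for every $r$, with some $N=N(X,r)$, then $X_\eta$ is smooth.
\end{theorem}

So the coefficient $r$ is optimal, and smoothness of the generic fiber is necessary. By (ii), the valuation of the Jacobian alone does not control the constants. Our proof does not make $C$ explicit, and we do not know whether it can be taken logarithmic in $D$.

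\subsection{Sketch of the proofs}
As in \cite{CN}, we write the syntomic complex as the fiber of a map $\HK(X,r)\to\DR(X,r)$, where the first term is a Frobenius eigenspace that depends only on $X_1$. Following Beilinson \cite{Be}, we compare $X$ with a hypercovering $Y^\bullet$ by log-smooth schemes. \'Etale cohomology satisfies descent, and the semistable theorem applies to $Y^\bullet$. It remains to measure the failure of descent for $\HK$ and for $\DR$.

\subsubsection{The constant term}
In Section~2 we choose $Y^\bullet$ of bounded complexity, over extensions of $K$ of bounded degree. In Section~3 we show that the error for $\HK$ is uniformly bounded in any algebraic family of schemes of characteristic $p$. This uses the rational cdh descent of Elmanto-Morrow \cite{EM} and transfers in topological cyclic homology.

\subsubsection{The linear term}
For each of the $r$ graded pieces of $\DR$, we show in Sections~4 and~5 that the error is killed by the first power of the Jacobian ideal, up to a constant, when $X$ is a local complete intersection. The Hodge cohomology of $Y^\bullet$ is hard to control directly. But the Hodge-Tate decomposition identifies it, up to a constant, with $\rg(X_\C,\so^+)$, and this has traces along the finite projections of $X$ to affine space. We then use the classical identity that expresses multiplication by a Jacobian through traces (cf.~\cite{LS}).

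\subsubsection{Notation and conventions}
A \emph{$p^N$-isomorphism} is a map whose kernel and cokernel are killed by $p^N$. A \emph{$p^N$-quasi-isomorphism} induces such maps on cohomology. For a complex $M$ we put $M_n=M\otimes^L\Z/p^n$, and $[M\to M']$ is the mapping fiber. A complex of abelian groups is quasi-isomorphic to the sum of its shifted cohomology groups, so
\begin{equation}\label{uct}
H^i(M_n)\simeq H^i(M)/p^n\oplus H^{i+1}(M)[p^n].
\end{equation}

\section{Standard log-schemes and period maps}
This section recalls the period maps, and constructs the hypercoverings to which we will apply the semistable comparison theorem.

\subsection{Period maps}
Let $Y$ be a log-scheme that is flat over $\Z_p$ or of characteristic $p$. Write $\rg_{\crr}(Y)$ for the derived log-crystalline cohomology of $Y_1$ over $\Z_p$. In the flat case, this is the $p$-completed derived log de Rham complex of $Y$. Its Hodge filtration has graded pieces $\LL^j(Y)[-j]$, where $\LL^j(Y)=\rg(Y,\wedge^jL_{Y/\Z_p})^\wedge$. For flat local complete intersections, and for the log-smooth schemes used below, one recovers the usual filtered crystalline cohomology \cite[Th.~3.27, 7.22]{Bh}. Put
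\begin{gather*}
\HK(Y,r)=[\rg_{\crr}(Y)\xrightarrow{p^r-\varphi}\rg_{\crr}(Y)],\qquad\DR(Y,r)=\rg_{\crr}(Y)/F^r,\\
\Syn(Y,r)=[\HK(Y,r)\to\DR(Y,r)].
\end{gather*}
The complex $\mathscr S_n(r)$ is the sheafification of $\Syn(-,r)_n$.

The completed cotangent complex of $\so_K$ over $\Z_p$ is a cyclic module whose length is bounded in terms of $p$ and $e$. By transitivity,
\begin{equation}\label{absrel}
\LL^j(Y)\to\rg(Y,\wedge^jL_{Y/\so_K})^\wedge
\end{equation}
is a $p^{c}$-quasi-isomorphism, with $c=c(p,e,j)$. The same holds over the base $\so_K^\times$, which is $\so_K$ with the log-structure of the closed point.

Let $Y$ be of finite type over $\so_K$, with log-structure trivial on $Y_K$. Let $\mathrm{Spa}(S,S^+)$ be a strictly totally disconnected perfectoid space over $Y_\eta$. Then $\mathrm{Spf}\,S^+$, with the log-structure $\so\cap\so[1/p]^\times$, maps to $Y$. This log-structure is uniquely divisible modulo units, so the cohomology $\rg_{\crr}$ of $S^+$ is $\A_{\crr}(S^+)$ with or without it (cf.~\cite{Be,Bh}). Pull back to $S^+$, use the fundamental exact sequence, and take the limit over $S$. This gives the functorial period map
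$$\alpha:\quad\Syn(Y,r)_n\to\rg_v(Y_\eta,\Z/p^n(r)')=\rg_{\eet}(Y_\eta,\Z/p^n(r)').$$
Its sheafification is \eqref{FMmap}, by the comparison of algebraic and analytic nearby cycles \cite[Th.~3.5.13]{Hu}. The usual normalizations of the fundamental exact sequence differ by powers of $p$ that depend only on $p$ and $r$, and the choice does not affect our statements.

For $S$ over $\C$, the module $\mathrm{gr}^j\A_{\crr}(S^+)$ is free over $S^+$ on $\xi^j/j!$, where $\xi$ generates $\ker\theta$. So the same pullback gives, for $q\geq0$, a functorial $\so(Y)$-linear map
$$\HT:\quad\bigoplus_{j\leq q}\LL^j(Y)\widehat\otimes_{\so_K}\so_\C[-j]\to\rg(Y_\C,\so^+).$$
The target is $v$-cohomology. It is almost isomorphic to $\mathrm{holim}_n\rg_{\eet}(Y_\C,\so^+/p^n)$ \cite{Sc1,Sc2}.

\subsection{Standard schemes}
\begin{definition}
A \emph{standard algebra} over a domain $V$ is an algebra
$$B=V[u_1,v_1,\dots,u_s,v_s]/(u_iv_i-w_i)_{1\leq i\leq s},$$
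where $w_i$ is the product of a nonzero element of $V$ and a monomial in the $u_j,v_j$ with $j<i$. A \emph{standard $V$-scheme} is a finite disjoint union of affine schemes, each \'etale over some polynomial ring $B[z_1,\dots,z_l]$.
\end{definition}

Suppose that the coefficients of the $w_i$ are monomials in $t_1,\dots,t_c\in V$. Then $B=V\otimes_{\Z[\N^c]}\Z[Q_s]$, where $Q_0=\N^c$ and, in additive notation,
$$Q_i=\{(x,a)\in Q_{i-1}^{\rm gp}\oplus\Z:\ x\in Q_{i-1},\ x+aw_i\in Q_{i-1}\},\qquad u_i=(0,1),\quad v_i=(w_i,-1).$$
These monoids are fine and saturated, and $B$ is log-smooth over $(V,\N^c)$. For $V=\so_K$ we can rescale the variables and take $c=1$, $t_1=\varpi$. Thus a standard $\so_K$-scheme is log-smooth over $\so_K^\times$. Its log-structure is $\so\cap\so[1/p]^\times$ by \cite[Th.~11.6]{Ka2}, so it is preserved by all morphisms of schemes. Standard schemes over rings of integers will always carry this log-structure.

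\begin{proposition}\label{standard}
Let $Y$ be standard, of relative dimension $\leq d$, over $\so_{K'}$ for a finite extension $K'/K$. There is $c=c(p,e,[K':K],d,r,q)$ such that $p^c$ kills:

{\rm(i)} $H^i(\Cone\alpha)$ and $H^i(\HK(Y,r)_n)$, for $i\leq r-1$, as well as the cokernel of $H^r(\alpha)$;

{\rm(ii)} $H^i(\Cone\HT)$, for $i\leq q$.
\end{proposition}
\begin{proof}
The injection $\so_{K'}\otimes_{\so_K}\so_\C\to\prod_{K'\to\C}\so_\C$ has cokernel killed by the different, so we may assume $K'=K$.

We first reduce to semistable $Y$. The dual cone of $Q_s$ is the cone over a lattice polytope $\Pi_s=\{(x,y):x\in\Pi_{s-1},\ 0\leq y\leq w_s(x)\}$. Such a polytope has a unimodular triangulation \cite{DHZ}. Indeed, take one for $\Pi_{s-1}$, and refine its inverse image to a triangulation that uses all lattice points. A simplex of the refinement has its vertices above those of a unimodular simplex. At most one of the latter is covered twice, and then by consecutive lattice points. So this simplex is unimodular.

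The triangulation gives a proper log-\'etale map $\pi:Y'\to Y$, with $Y'$ semistable, $Y'_\eta=Y_\eta$, and $\mathrm R\pi_*\so=\so$ \cite[Th.~11.3]{Ka2}. Hence $\LL^j(Y)=\LL^j(Y')$. The conjugate filtration modulo $p$ then gives $\rg_{\crr}(Y)=\rg_{\crr}(Y')$. So we may replace $Y$ by $Y'$. All the complexes are uniformly bounded below, so it suffices to argue locally.

Claim (i) now follows from \cite[Th.~1.1, Cor.~5.2]{CN}. These say that, on a semistable scheme, $\alpha$ is a $p^c$-isomorphism on cohomology sheaves in degrees $\leq r$, and the cohomology sheaves of $\HK(-,r)_n$ in degrees $<r$ are killed by $p^c$, with $c=c(p,e,d,r)$.

For (ii), take an affine open with semistable coordinates $x_1,\dots,x_d$ that are invertible on the generic fiber. Let $R_\C$ be its completed coordinate ring over $\so_\C$. By Faltings' computation (see \cite[\S5]{Sc1}, \cite[\S3]{CK}), the cup products of the Kummer classes of the $x_j$ give a $p^c$-isomorphism $\wedge^iR_\C^d\to H^i(Y_\C,\so^+)$. We have $t=(\zeta_p-1)\xi$ in $\mathrm{gr}^1\A_{\crr}$, up to a unit. So $\HT$ sends $d\log x_j$ to $\zeta_p-1$ times its Kummer class, up to a unit (cf.~\cite[Prop.~8.15]{BMS1}). As pullback is multiplicative, it sends a product of $i$ such forms to $i!(\zeta_p-1)^i$ times the cup product. We conclude by \eqref{absrel}.
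\end{proof}

\subsection{Uniformization in bounded families}
Let $V$ be a valuation ring. A morphism $Y\to Z$ of finitely presented $V$-schemes will be called a \emph{covering} if $Y\sqcup(Z\otimes V/a)\to Z$ is an $h$-covering for some nonzero $a\in V$. Coverings are stable under composition and pullback.

Over $\so_K$, a point of $Z$ with values in a $p$-torsion free valuation ring lifts to $Y$ after an extension of that ring. Hence $Y_\eta\to Z_\eta$ is a $v$-cover, and $Y_0\to Z_0$ is surjective if $Z$ is flat.

\begin{lemma}\label{cover}
If the fraction field of $V$ is algebraically closed of characteristic $0$, every affine $V$-scheme $Z$ of finite presentation has a covering by a standard scheme.
\end{lemma}
\begin{proof}
The reduced closures of the irreducible components of the generic fiber are flat, hence finitely presented \cite[I.3.4.7]{RG}, and they form a covering. Taking projective closures, we may assume that $Z$ is integral, flat and projective. The case of relative dimension $d=0$ is clear. Otherwise, descend $Z$ to a flat projective scheme over a finitely generated subring $A\subset V$.

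By de Jong \cite[Th.~5.9]{dJ2}, after an alteration of the base this scheme has an alteration $Z^{(d)}$ which is the top of a tower of nodal curves $Z^{(d)}\to\dots\to Z^{(0)}$ over the new base $Z^{(0)}$. Moreover, there are proper closed subsets $D^{(i)}\subset Z^{(i)}$ with the following properties. The curve $Z^{(i+1)}\to Z^{(i)}$ is smooth outside $D^{(i)}$. The set $D^{(i+1)}$ is the union of the preimage of $D^{(i)}$ and of disjoint sections through the smooth locus. By \cite[Th.~8.2]{dJ1} we may assume that $Z^{(0)}$ is regular and $D^{(0)}$ is a strict normal crossings divisor. The map from $\Spec V$ lifts to $Z^{(0)}$. After localizing, we have $Z^{(0)}=\Spec A$ for a new $A\subset V$, and $D^{(0)}=\{t_1\cdots t_c=0\}$.

We claim that $Z^{(i)}$ has an $h$-covering by finitely many affine schemes $Y$ as follows. Each $Y$ is \'etale over some $B[z_1,\dots,z_l]$, where $B$ is a standard $A$-algebra whose coefficients are monomials in the $t_j$. The preimage of $D^{(i)}$ lies in $\{t_1\cdots t_cz_1\cdots z_l=0\}$. For $i=d$, base change to $V$ then proves the lemma.

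Given such a $Y$ over $Z^{(i)}$, pull back the curve $Z^{(i+1)}$. Near a smooth point, it is \'etale over $Y[z]$, and we can arrange that a section through the point is $z=0$. Near a node, it is \'etale locally $uv=f$, where $f$ is invertible outside $t_1\cdots t_cz_1\cdots z_l=0$. Since $Y$ is log-regular for this divisor, $f$ is locally a unit times a monomial \cite[Th.~11.6]{Ka2}. So we may assume that
$$uv=z_1^{n_1}\cdots z_l^{n_l}w,$$
with $w$ a monomial in the $t_j,u_j,v_j$. If all $n_j$ are zero, this has the required form. If $n_1>0$, say, blow up $(u,z_1)$. On the chart $z_1=uz_1'$ we can eliminate $v$, and we get $B[u,z_1',z_2,\dots,z_l]$, which has the required form. On the chart $u=z_1u'$ we get the same equation with $n_1$ lowered by one. Induction on $\sum n_j$ proves the claim.
\end{proof}

A sequence of affine schemes, or of finite diagrams of affine schemes, over rings $A_\nu$ is \emph{bounded} if it comes from a finitely presented one over $\prod_\nu A_\nu$. Equivalently, it can be given with bounded numbers of variables and equations, and bounded degrees.

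\begin{proposition}\label{hyper}
Let $X^\nu$ be a bounded sequence of affine schemes over rings of integers $\so_{K_\nu}$, and let $q\geq0$. After passing to a subsequence, there is a bounded sequence of $q$-truncated hypercoverings $Y^{\nu,\bullet}\to X^\nu$ whose terms are disjoint unions of standard schemes over rings $\so_{K'}$, with $[K':K_\nu]$ bounded.
\end{proposition}
\begin{proof}
Fix a nonprincipal ultrafilter, and let $O$ be the ultraproduct of the $\so_{K_\nu}$. A finite extension of its fraction field is an ultraproduct of extensions $K'_\nu/K_\nu$ of constant degree. The ultraproduct $O'$ of the $\so_{K'_\nu}$ is a valuation ring, finite free over $O$. The union $V$ of these rings $O'$ satisfies the hypothesis of Lemma~\ref{cover}. By finite presentation, every finitely presented affine $O$-scheme therefore has a covering by a standard $O'$-scheme, for some $O'$.

The $X^\nu$ define a finitely presented $O$-scheme. Cover it, and then its successive coskeleta, to get a split $q$-truncated hypercovering with standard terms. The ring $O$ is the filtered colimit of the products $\prod_{\nu\in I}\so_{K_\nu}$, for $I$ in the ultrafilter. So the hypercovering, its \'etale charts and the $h$-coverings involved descend to one such product. After shrinking $I$, the finitely many nonzero scalars involved have nonzero components.
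\end{proof}

\section{Syntomic computations in characteristic $p$}
We now bound the cohomology of $\HK(-,r)$ below degree $r$. The bound must be uniform both in families and under \'etale localization.

For a quasi-compact separated $\F_p$-scheme $Z$, let $\Z_p(r)(Z)$ be the complex of Bhatt-Morrow-Scholze. We use the following facts from \cite[\S\S7--8]{BMS2} and \cite[\S\S5--6]{AMMN}.

(a) It is the fiber of $1-\varphi/p^r$ on the $r$-th Nygaard step of $\rg_{\crr}(Z)$. Multiplication by $p^r$ factors through that step. So there are natural maps in both directions between $\Z_p(r)(Z)$ and $\HK(Z,r)$, with composites $p^r$.

(b) The absolute Frobenius $\mathrm{Fr}$ of $Z$ acts on it by $p^r$.

(c) If $Z$ is smooth over a perfect field, then $H^i(Z,\Z/p^n(r))=H^{i-r}_{\eet}(Z,W_n\Omega^r_{\log})$.

(d) The spectrum $\TC(Z)$ has a functorial complete filtration with graded pieces $\Z_p(j)(Z)[2j]$, $j\geq0$. If $Z$ is covered by $b$ affine opens, then $\Z_p(j)(Z)$ lies in degrees $\leq j+b$.

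By (d), there is a spectral sequence $H^i(Z,\Z/p^n(j))\Rightarrow\pi_{2j-i}(\TC(Z)/p^n)$, in which only the weights $j\leq s+b$ contribute to $\pi_s$. By (b), a differential between weights $j<j'$ is killed by $p^j$. The same holds integrally.

\subsection{Finite flat covers and blow-ups}
\begin{lemma}\label{transfer}
Let $g:Z'\to Z$ be finite locally free of degree $\delta>0$. Assume that $Z$ is covered by $b$ affine opens on which $g_*\so$ is free. The kernel of $g^*$ on $H^i(Z,\Z/p^n(r))$ is killed by $p^N$, with $N=N(p,i,r,\delta,b)$.
\end{lemma}
\begin{proof}
On $\TC$, the map $g_*g^*$ is multiplication by $[g_*\so]\in K_0(Z)$, and $([g_*\so]-\delta)^b=0$. So $\delta^b$ kills the kernel of $g^*$ on $\pi_*(\TC(Z)/p^n)$.

Let $g^*x=0$. A bounded power of $p$ times $x$ is a permanent cycle. Represent it by $y\in\pi_{2r-i}(\TC(Z)/p^n)$, of filtration $\geq r$. Then $g^*y$ has filtration $\geq r+1$, so it is killed by
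$$\Theta=\prod_{r<j\leq2r-i+b}(\mathrm{Fr}-p^j).$$
Hence $\delta^b\Theta y=0$. On weight $r$, the operator $\Theta$ is multiplication by a fixed nonzero integer. So a bounded multiple of $x$ lies in the image of the differentials. These are bounded in number, and each is killed by $p^r$.
\end{proof}

\begin{lemma}\label{blowup}
Let $Z'\to Z$ be a proper map of separated $\F_p$-schemes of finite type that is an isomorphism outside a closed subscheme $G\subset Z$. Let $E$ be the preimage of $G$. Given $i$ and $r$, there is $N$ with the following property, for all affine morphisms $U\to Z$ and all $n$. If $x\in H^i(U,\Z/p^n(r))$ vanishes on $U_{Z'}$ and on $U_G$, then $p^Nx$ lies in a subquotient of $H^{i-1}(U_E,\Z/p^n(r))$. In particular, $p^{M+N}x=0$ if $p^M$ kills that group.
\end{lemma}
\begin{proof}
Let $\Phi(U)$ be the total fiber of $\Z_p(r)$ on the square formed by $U,U_{Z'},U_G,U_E$. Then $\Phi(U)[1/p]=0$, by Elmanto-Morrow \cite{EM}. We recall why. Both $KH$ and the fiber of $K\to\TC$ take abstract blow-up squares of quasi-compact quasi-separated schemes to cartesian squares \cite[App.~A]{LT}. In characteristic $p$ we have $K[1/p]=KH[1/p]$ \cite{We}. So the total fiber of $\TC[1/p]$ vanishes, and its spectral sequence degenerates by (b).

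We claim that each $H^a(\Phi(U))$ is killed by a power of $p$ independent of $U$. Using a finite affine cover of $Z$, we may assume that $Z$ is affine. Suppose that the exponents are unbounded along a sequence $U_\nu=\Spec B_\nu$, and take $U=\Spec\prod_\nu B_\nu$. The group $H^a(\Phi(U))$ is derived $p$-complete and torsion, so it has bounded exponent \cite{Bh2}. It has each $H^a(\Phi(U_\nu))$ as a direct summand, which is a contradiction.

The lemma follows from the claim, \eqref{uct}, and the Mayer-Vietoris sequence.
\end{proof}

\subsection{Vanishing in families}
\begin{proposition}\label{charp}
Let $\Sigma\to Z\to T$ be morphisms of separated $\F_p$-schemes of finite type, the first one surjective, and let $i\leq r$. There is $N$ with the following property. Let $t$ be a point of $T$ with values in a perfect field, let $U\to Z_t$ be an affine \'etale morphism, and let $x\in H^i(U,\Z/p^n(r))$. If $i=r$, assume that $x$ vanishes on $U\times_Z\Sigma$. Then $p^Nx=0$.
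\end{proposition}
\begin{proof}
We use induction on $\dim Z$, for all $i\leq r$ at once. Apply Lemma~\ref{blowup} first with $G=Z_{\rm red}$ and $Z'$ empty, and then to the cover by irreducible components. This reduces us to integral $Z$. We may assume that $T$ is integral and dominated by $Z$. By induction, we may shrink $T$. We may also replace $T$ by a finite radicial cover and reduce $Z$ again, since $t$ lifts to such a cover.

Apply de Jong's theorem \cite[Th.~4.1]{dJ1} over the perfect closure of the function field of $T$, and spread out. We obtain an alteration $Z'\to Z$, smooth over $T$, and an open subset of $Z'$ that is dense in every fiber over $T$ and admits a $Z$-morphism to $\Sigma$. By (c), $x$ vanishes on $U_{Z'}$. Indeed, the group is zero if $i<r$, and a section of $W_n\Omega^r_{\log}$ is determined by its restriction to a dense open.

By flattening \cite[I.5.2.2]{RG}, there is a modification $Z''\to Z$ over which the strict transform of $Z'$ is finite locally free. By Lemma~\ref{transfer}, a bounded multiple of $x$ vanishes on $U_{Z''}$. The center $G$ of the modification and its preimage $E$ have dimension $<\dim Z$. By induction, a bounded multiple of $x$ vanishes on $U_G$, and $H^{i-1}(U_E,\Z/p^n(r))$ has bounded exponent. Lemma~\ref{blowup} finishes the proof.
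\end{proof}

\section{Hodge-Tate cohomology and the Jacobian ideal}
This section contains the estimates that involve $h$. They do not depend on the degrees of the equations. Let $X\subset\A^m_{\so_K}$ be closed and flat, with $X_K$ smooth of pure dimension $d$ and $p^h\in\Jac(X)$. Let $U$ be affine and \'etale over $X$, and let $R$ be the $p$-adic completion of $\so(U)$. Put $P=\so_K\{T_1,\dots,T_d\}$.

\subsection{Finite projections}
\begin{lemma}\label{proj}
The element $p^h$ is a sum of $\binom md$ elements $J\in R$, each with the following property. There are a finite map $g:P\to R$, flat after inverting $p$, and an element $\varepsilon=\sum a_s\otimes b_s$ of $R\otimes_PR$ that kills the diagonal ideal and satisfies $\sum a_sb_s=J$. For any $P[1/p]$-algebra $B$, we then have
\begin{equation}\label{trace}
Jx=\sum_sa_s\Tr(b_sx),\qquad x\in R\otimes_PB.
\end{equation}
\end{lemma}
\begin{proof}
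Let $x_1,\dots,x_m$ be the coordinates. Their differentials generate $\widehat\Omega^1_R$. So $\Fitt_d\widehat\Omega^1_R$ is the sum of the ideals $\Fitt_0(\widehat\Omega^1_R/(dx_{i_1},\dots,dx_{i_d}))$.

Choose $\phi_1,\dots,\phi_d\in R$ such that $R/\varpi$ is finite over $k[\phi_1,\dots,\phi_d]$, and put $g(T_s)=x_{i_s}+\phi_s^{p^l}$. We claim that $g$ is finite for large $l$. Let $v$ be a valuation of a residue field of $R/\varpi$ that is trivial on $k$ and negative somewhere on $R/\varpi$. Then $\mu=\min_sv(\phi_s)<0$. Integral equations for the $x_i$ give $v(x_i)\geq M\mu$, with $M$ independent of $v$. If $p^l>M$, some $g(T_s)$ therefore has negative valuation. By the valuative criterion, $g$ is finite modulo $\varpi$, and hence finite. It is flat on the generic fibers, since both are smooth of pure dimension $d$.

We have $dg(T_s)\equiv dx_{i_s}$ modulo $p^l$. For $l>h$, it follows that $p^h$ lies in the sum of the $\binom md$ ideals $\Fitt_0\Omega^1_{R/P}$. If $I$ is the diagonal ideal, then $\Fitt_0\Omega^1_{R/P}$ is the image of $\Fitt_0I$, and $\Fitt_0I$ kills $I$. This gives $\varepsilon$.

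Let $B'=R\otimes_PB$. The right side of \eqref{trace} is the trace of $(1\otimes x)\varepsilon=(x\otimes1)\varepsilon$ on $B'\otimes_BB'$, over the first factor. Multiplication by $\varepsilon$ is the product map to $B'$ followed by $y\mapsto(y\otimes1)\varepsilon$. So its trace is $J$, which proves \eqref{trace}.
\end{proof}

\begin{proposition}\label{HTprop}
For $i\leq q$, the cokernel of
$$\HT:\quad\bigoplus_{j\leq q}H^{i-j}(\LL^j(U)\widehat\otimes_{\so_K}\so_\C)\to H^i(U_\C,\so^+)$$
is killed by $p^{h+c}$, with $c=c(p,e,d,q)$.
\end{proposition}
\begin{proof}
Let $J$ and $g$ be as in Lemma~\ref{proj}, and let $\mathbf D$ be the closed unit polydisk over $\C$. The map $g:U_\C\to\mathbf D$ is finite, so $g_*$ is exact on \'etale sheaves \cite[Prop.~2.6.3]{Hu}. The trace maps $g_*\so^+$ to $\so^+$, as one checks at each point. By \eqref{trace}, multiplication by $J$ on $g_*\so^+$ equals $\sum_sa_s\circ g^*\circ\Tr\circ b_s$. Reduce modulo $p^n$, and pass to cohomology and to the limit. Allowing one factor $p$ for the almost isomorphism with $v$-cohomology, we get
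$$pJ\cdot H^i(U_\C,\so^+)\subset R\cdot g^*H^i(\mathbf D,\so^+).$$
By Proposition~\ref{standard}(ii) and \eqref{absrel}, the cokernel of $\HT$ for $P$ is killed by $p^c$. The image of $\HT$ for $U$ is an $R$-module, so it contains $p^{c+1}J\cdot H^i(U_\C,\so^+)$. Now sum over the elements $J$.
\end{proof}

\subsection{Torsion in derived differential forms}
\begin{proposition}\label{torsion}
Let $0\leq j,s\leq r+1$, and let $M=H^{-s}(\wedge^j\widehat L_{R/\so_K})$. The $p$-power torsion of $M$, which is all of $M$ if $s>0$, is killed by:

{\rm(i)} $p^{h+c}$, with $c=c(p,r,m)$, if $X$ is a local complete intersection;

{\rm(ii)} $p^{ah}$, with $a=a(r,m)$, in general.
\end{proposition}
\begin{proof}
(i) The question is local on $X$. So we may assume that the cotangent complex is a map $u:E\to F$ of free modules of ranks $l=m-d$ and $m$, with $l>0$. Its $j$-th exterior power is the Koszul complex with terms $\Gamma^sE\otimes\wedge^{j-s}F$. Let $J$ be a maximal minor of $u$, so that $F=F'\oplus F''$ and $J=\det(E\to F')$. We show that, for an integer $\gamma=\gamma(j,m)\neq0$, multiplication by $\gamma J$ is homotopic to a map that factors through the free module $\wedge^jF''$ in degree $0$. Then $\gamma J$ kills the torsion. These minors generate $\Jac(X)$, so (i) follows.

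It suffices to treat the generic matrix. Let $\Lambda$ be the polynomial ring over $\Q$ on its entries. Over $\Lambda[1/J]$ we have $F=u(E)\oplus F''$. Let $H:F\to E$ be $u^{-1}$ on the first summand and $0$ on the second, and extend it to an odd derivation. Then $\mathsf N=dH+Hd$ acts by $s+b$ on $\Gamma^sE\otimes\wedge^bu(E)\otimes\wedge^{j-s-b}F''$. Choose $f\in\Q[x]$ with $f(b)=1/b$ for $1\leq b\leq j$. Then $H'=Hf(\mathsf N)$ is a homotopy between the identity and the projection onto $\wedge^jF''$.

It remains to see that $JH'$ is defined over $\Lambda$, for we can then clear denominators. This can be checked over the discrete valuation ring $\Lambda_{(J)}$. There, choose bases $(e_i)$ and $(f_i)$ in which $E\to F'$ is $\mathrm{diag}(1,\dots,1,J)$. Let $\partial$ be contraction with $J^{-1}f_l^*$, and let $\Pi=u(e_l)\wedge\partial$. Then
$$H=H_0+e_l\partial,\qquad\mathsf N=\mathsf N_0+\Pi,$$
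where $H_0$ and $\mathsf N_0$ have no poles. The operator $\Pi$ is an idempotent commuting with $\mathsf N_0$, and $\partial\Pi=\partial$. Therefore
$$H'=Hf(\mathsf N_0)+(H_0\Pi+e_l\partial)\big(f(\mathsf N_0+1)-f(\mathsf N_0)\big),$$
which has at most a simple pole.

(ii) Take $J,g,\varepsilon$ as in Lemma~\ref{proj}. Since $P$ is normal, $\Tr(R)\subset P$. By \eqref{trace}, multiplication by $J$ on $R$ factors through a finite free $P$-module. Let $A=R\otimes^L_PR$, and let $\mathscr I$ be the fiber of $A\to R$. Then $(J\otimes1)\varepsilon$ kills all homotopy groups of $\mathscr I$. By the Postnikov filtration, $J^{2s}$ kills $\mathrm{HH}_s(R/P)=\pi_{s-1}(\mathscr I\otimes^L_AR)$ for $s\geq1$.

Put $L=L_{R/P}$. We show by induction on $s$ that $\pi_s(\wedge^bL)$, for $b\geq1$, is killed by a power of $J$ that depends only on $s$ and $b$. In the spectral sequence $\pi_s(\wedge^bL)\Rightarrow\mathrm{HH}_{s+b}(R/P)$, the term $\pi_sL$ receives no differentials. Its own differentials land in subquotients of $\pi_{s-b}(\wedge^bL)$, with $b\geq2$. This gives the case $b=1$. A bounded power $J^c$ is then null on $\tau_{\leq s}L$ (homological truncation). By functoriality, $J^{bc}$ is null on its $b$-th exterior power, which has the same $\pi_s$ as $\wedge^bL$. This completes the induction.

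By transitivity, the cone of $R\otimes_P\widehat\Omega^j_P\to\wedge^j\widehat L_{R/\so_K}$ has cohomology killed by $J^{c(r)}$ in the degrees concerned. The source is free and lies in degree $0$, so $J^{2c(r)}$ kills the torsion of $M$. Since $p^h$ is a sum of $\binom md$ such elements $J$, we obtain (ii).
\end{proof}

\section{Global applications}
\subsection{Syntomic complexes and $p$-adic nearby cycles}
Theorem~\ref{main} follows, by passing to stalks, from the next statement, which requires no localization.

\begin{theorem}\label{local}
Let $X\subset\A^m_{\so_K}$ be as in Section~4, defined by equations of degree $\leq D$. Let $U$ be affine and \'etale over $X$. For $-1\leq i\leq r-1$, the $i$-th cohomology group of the cone of
$$\alpha:\quad\Syn(U,r)_n\to\rg_{\eet}(U_\eta,\Z/p^n(r)')$$
is killed by $p^N$, with $N$ as in Theorem~\ref{main}. Moreover, $p^C$ kills $H^i(\HK(U,r)_n)$ for $0\leq i\leq r-1$.
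\end{theorem}
\begin{proof}
Fix $p,e,r,m,D$. If no constant $C$ works, there is a sequence $(K_\nu,X^\nu,h_\nu)$ whose $\nu$-th term violates the statement with $C=\nu$. It is bounded. Put $q=r+5$, and pass to a subsequence with hypercoverings as in Proposition~\ref{hyper}. It suffices to find a constant that works for this subsequence. We drop $\nu$ from the notation. Below, $C$ stands for constants independent of $\nu$, $U$ and $n$.

Let $Y^\bullet$ be the pullback of the hypercovering to $U$. Its terms are again disjoint unions of standard schemes. For a functor $\Phi$, let $\Phi(Y^\bullet)$ be the homotopy limit of the $q$-truncated cosimplicial complex, and put
$$Z_\Phi=\Cone\big(\Phi(U)\to\Phi(Y^\bullet)\big).$$
By $v$-descent, $U$ and $Y^\bullet$ have the same \'etale cohomology of generic fibers, and the same cohomology of $\so^+$, in degrees $<q$. By Proposition~\ref{standard}(i), the cone of $\alpha$ for $Y^\bullet$ has cohomology killed by $p^C$ in degrees $\leq r-1$. So we must bound the cohomology of $Z_{\Syn}=[Z_{\HK}\to Z_{\DR}]$ modulo $p^n$.

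\smallskip
$\bullet$ \emph{$H^i((Z_{\HK})_n)$ is killed by $p^C$ for $-1\leq i\leq r-1$.}
By Proposition~\ref{standard}(i), this holds for $H^i(\HK(Y^\bullet,r)_n)$. It remains to bound $H^i(\HK(U,r)_n)$ for $0\leq i<r$, and the kernel of the pullback to $Y^0$ for $i=r$.

If $p^l\geq e$, the $l$-th power of the Frobenius of $U_1$ factors through $U_0$. By facts (a) and (b) of Section~3, we may thus replace $\HK(U,r)$ by $\Z_p(r)(U_0)$, at the cost of $p^C$.

Stratify the special fiber of the $0$-th term of the hypercovering of $X$ by the vanishing or non-vanishing of the coordinates $u_i,v_i$. Let $\Sigma$ be the disjoint union of the strata. The maps $\Sigma\to X_0$ are surjective and form a bounded sequence. They are therefore fibers of a single morphism over an $\F_p$-scheme $T$ of finite type. After stratifying $T$ and discarding strata, we may assume that this morphism is surjective. Proposition~\ref{charp} now gives the bound for $i<r$.

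For $i=r$, it gives the bound once we know that a class that vanishes on the log-scheme $Y^0$ also vanishes on the scheme $\Sigma_U$. On a stratum, each element of the chart is either zero or a unit. So the stratum, with its induced log-structure, is the product of its underlying scheme with a log-point $(\Spec\F_p,Q)$. Evaluation on the thickening $(\Z_p,Q)$, where $Q\setminus\{0\}$ maps to $0$, gives a Frobenius-equivariant augmentation of the crystalline cohomology of this log-point. By the K\"unneth formula, the map from $\HK$ of the stratum to $\HK$ of the log-stratum has a retraction. This proves what we need.

\smallskip
$\bullet$ \emph{$H^i((Z_{\DR})_n)$ is killed by $p^N$ for $-2\leq i\leq r$.}
Assume first that $X$ is a local complete intersection. Consider the maps
$$\rho^{a,j}:\quad H^a(\LL^j(U))\to H^a(\LL^j(Y^\bullet)),\qquad 0\leq j<r,\quad-r-1\leq a<q-j.$$
By Proposition~\ref{standard}(ii) and $v$-descent, the map
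$$\HT:\quad\bigoplus_{j\leq q}H^{i-j}(\LL^j(Y^\bullet)\widehat\otimes_{\so_K}\so_\C)\to H^i(U_\C,\so^+)$$
has kernel killed by $p^C$ for $i<q$. By Proposition~\ref{HTprop}, its composite with the pullback from $U$ has cokernel killed by $p^{h+C}$. Hence so does this pullback. Now $\so_K$ is a direct summand of the topological $\so_K$-module $\so_\C$. Therefore $p^{h+C}$ kills the cokernel of $\rho^{a,j}$.

The kernel of $\rho^{a,j}$ is torsion. This is clear for $a\neq0$. For $a=0$, pullback of forms along the surjection $Y^0_\eta\to U_\eta$ is injective, by generic smoothness. By Proposition~\ref{torsion}(i) and \eqref{absrel}, the kernel is killed by $p^{h+C}$.

The group $H^a(Z_{\LL^j})$ is an extension of $\ker\rho^{a+1,j}$ by $\mathrm{coker}\,\rho^{a,j}$. Only one of the two involves $h$. For $a\geq0$ the kernel is zero, because $U$ is affine. For $a<0$ the cokernel is killed by $p^C$, by \eqref{absrel} and the log-smoothness of the terms of $Y^\bullet$. So $p^{h+C}$ kills $H^a(Z_{\LL^j})$. By \eqref{uct}, it also kills $H^a((Z_{\LL^j})_n)$ for $a+j\leq q-2$. The complex $Z_{\DR}$ has a filtration with the $r$ graded pieces $Z_{\LL^j}[-j]$. This gives the exponent $rh+C$.

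For general $X$, use Proposition~\ref{torsion}(ii) in the same argument. The two bounds together prove the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{forms}]
The map $\exp$ is the boundary map $H^{i-1}(\DR(X,r)_n)\to H^i(\Syn(X,r)_n)$ followed by $\alpha$. So Theorem~\ref{local} gives the claim for $\exp$. The fiber of $\DR(X,r)_n\to\Omega^{<r}(X_n)$ has $r$ graded pieces. Their cohomology is bounded by \eqref{absrel}, \eqref{uct} and Proposition~\ref{torsion}. Since $i-1\leq r-2$, truncating the de Rham complex does not change $H^{i-1}$.
\end{proof}

\begin{remark}\label{degreer}
The proof also computes the cokernel in degree $r$. By Proposition~\ref{standard}(i), the map $H^r(\Syn(Y^\bullet,r)_n)\to H^r_{\eet}(U_\eta,\Z/p^n(r)')$ is a $p^C$-isomorphism. We have $H^r(\DR(U,r)_n)=0$, and $(Z_{\DR})_n$ has cohomology killed by $p^N$ in degrees $r-1$ and $r$. So, after enlarging $C$, the cokernel of $H^r(\alpha)$ agrees up to $p^N$ with that of
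$$H^r(\HK(U,r)_n)\to H^r(\HK(Y^\bullet,r)_n).$$
This map involves only the reductions modulo $p$.
\end{remark}

\subsection{Proof of Theorem~\ref{sharp}}
In the first two parts, $W=W(\overline\F_p)$. The schemes are strictly local, so stalks are global cohomology groups.

\subsubsection{The coefficient of $h$}
For $s\geq1$, let $h=sb$, $f=x^b-p^h$, and $A=W[x]/f$. The Jacobian ideal is $(x^{b-1})$, and it contains $p^h$. The normalization of $A$ is $W^b$, with factors indexed by the $b$-th roots of unity $\zeta$.

By Theorem~\ref{local}, the following two maps are isomorphisms up to constants independent of $s$ and $n$:
$$H^0(\DR(A,r)_n)\to H^1(\Syn(A,r)_n),\qquad W_n^b\xrightarrow{\exp}H^1_{\eet}(A[1/p],\Z/p^n(r)').$$
So it suffices to bound from below the exponent of the cokernel of $H^0(\DR(A,r)_n)\to W_n^b$. The group $H^1(\DR(A,r))$ has finite length. For large $n$, this exponent is therefore that of the cokernel of $H^0(\DR(A,r))\to W^b$.

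The group $H^0(\DR(A,r))$ consists of the locally constant elements of $W[1/p][x]/f^r$ that lie in the $W$-span of the $x^if^l/l!$, for $i<b$ and $l<r$. The locally constant element with value $\zeta^{b-1}$ at $x=\zeta p^s$ is
$$\frac{x^{b-1}}{p^{s(b-1)}}\sum_{l<r}\binom{(1-b)/b}{l}\frac{f^l}{p^{hl}}.$$
The binomial coefficients are nonzero and independent of $s$. The term $l=r-1$ shows that the order of $(\zeta^{b-1})_\zeta$ in the cokernel is at least $p^{s(b-1)+h(r-1)-O(1)}$. Since $s(b-1)+h(r-1)=(r-\frac1b)h$, this proves (i).

\subsubsection{Dependence on the degree}
Let $K=W[1/p](\zeta_{p^4})$ and $L=K(\varpi^{1/D})$, with $D\geq2$ prime to $p$. The different of $L/K$ has valuation $<1/e$, and $e\geq4p$. So $L$ has enough roots of unity in the sense of \cite[\S2.2.1]{CN}. By \cite[Th.~1.1(i)]{CN}, the kernel of $\alpha$ on $H^1(\Syn(\so_L^\times,r)_n)$ is killed by a power of $p$ independent of $D$. So is $H^1(\DR(\so_L^\times,r)_n)$, because the absolute different of $L$ has bounded valuation.

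Let $B=eD$, and choose $j$ with $p^j<B\leq p^{j+1}$. The complex $\rg_{\crr}(\so_L^\times)$ is $\mathscr D\to\mathscr D\,d\log x$, where $\mathscr D$ is the completed $W$-span of the $x^i/\lfloor i/B\rfloor!$, and $\varphi(x)=x^p$. For some $c=c(p,r)$, the series
$$\omega=p^c\sum_{l\geq0}p^{(r-1)(j-l)}x^{p^l}d\log x$$
converges in $\mathscr D\,d\log x$. We have $(p^r-\varphi)\omega=p^{c+r+(r-1)j}dx$, so $\omega$ defines a class in $H^1(\HK(\so_L^\times,r)_n)$. The coefficient of $x^{p^j}d\log x$ is $p^c$ in $\omega$, and it is divisible by $p^j$ in any exact form. So this class has order $\geq p^{j-c}$ for $n\geq j$. A bounded multiple of it lifts to a class $z\in H^1(\Syn(\so_L^\times,r)_n)$. The image of $z$ in $\HK$ has order $\geq p^{j-O(1)}$.

Take $A=\so_L[y]/(y^2-py)$. As an $\so_K$-algebra, it has complexity $\leq(2,D)$, and its Jacobian ideal contains $p^3$. Its generic fiber is $L\times L$. The two maps $A\to\so_L$ agree modulo $p$, so they induce the same map on $\HK$. If $p^N(\alpha(z),0)$ lies in the image of the period map of $A$, then $p^{N+O(1)}$ must kill the image of $z$ in $\HK$. Hence $N\geq\log_pD-O(1)$.

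For $X=\Spec\so_L$ we can take $h=1$. Classes that come from $\DR$ vanish in $\HK$. So $\alpha(z)$ has order $\geq p^{j-O(1)}$ modulo the image of $\exp$. This proves (ii).

\subsubsection{Smoothness of the generic fiber}
We may assume that $X$ is closed in $\A^m_{\so_K}$. Take $r=m+1$, and use one hypercovering for the weights $r$ and $r+1$. The complexes are bounded below, so the hypothesis on cohomology sheaves bounds the cohomology of $\Cone\alpha$ in degrees less than the weight. In the proof of Theorem~\ref{local}, the smoothness of $X_K$ was used only for $Z_{\DR}$. Reading that proof backwards, and passing to the limit over $n$, we find that $Z_{\DR(-,w)}[1/p]$ is acyclic in degrees $\leq w-2$, for $w=r$ and $w=r+1$.

Hence $Z_{\LL^r}[-r][1/p]$ is acyclic in degrees $\leq r-1$. So is $\LL^r(Y^\bullet)[-r][1/p]$, and therefore so is $\LL^r(X)[-r][1/p]$. The Koszul description shows that this last complex lies in degrees $\leq m=r-1$, so it is zero. But at a singular point of $X_\eta$, the fiber of the cotangent complex has $H^{-1}\neq0$. The fiber of its $r$-th exterior power then has the nonzero direct summand $\Gamma^r(H^{-1})[r]$. So $X_\eta$ has no singular point. This proves (iii).\qed

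\end{document}
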